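# Contact and no contact for a viscoelastic plate on a three-dimensional Navier–Stokes fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weak solutions for a three-dimensional incompressible fluid under a Kelvin–Voigt plate were constructed by Chambolle, Desjardins, Esteban and Grandmont up to the time when the plate touches the bottom. We prove that contact never occurs, for any weak solution and data of any size, if the initial shape is in $H^3$. The exponent 3 is sharp. A rougher plate can hit the bottom in finite time despite the no-slip condition, even starting from rest without forces. For square-root damping we construct global weak solutions whose contact times form a closed null set.

## 1. Introduction

Let $\omega\subset\mathbb R^2$ be a bounded Lipschitz domain and $\Omega_h=\{(x,z):x\in\omega,\ 0<z<h(x)\}$. The operators $\nabla,\operatorname{div},\Delta$ act in $x$ only. We write $D=(\nabla,\partial_z)$ and $u=(u',u_3)$. We study
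$$
\begin{aligned}
&\partial_tu+(u\cdot D)u-(\Delta+\partial_z^2)u+D\pi=f,\qquad D\cdot u=0&&\text{in }\Omega_{h(t)},\\
&h_{tt}+\Delta^2h+\nu\Delta^2h_t-\gamma\Delta h_t=g+\big[\pi-Du_3\cdot(-\nabla h,1)\big]_{z=h}&&\text{in }\omega .
\end{aligned}\tag{1}
$$
Here $u=h_te_3$ on $z=h$, and $u=0$ on the rest of the boundary. The plate is clamped: $h=1$ and $\partial_nh=0$ on $\partial\omega$. The bracket is the vertical fluid traction. The constants $\nu,\gamma\ge0$, with $\nu+\gamma>0$, give Kelvin–Voigt and square-root damping respectively. Throughout, $T<\infty$ is arbitrary and
$$
0\le h_0\in1+H^2_0(\omega),\quad h_1\in L^2(\omega),\quad u_0\in L^2,\quad f\in L^2_tL^2,\quad g\in L^2_tH^{-1}(\omega).
$$

### Previous results

In two dimensions, Grandmont and Hillairet [GH] excluded contact for a damped beam, and Liu [L] recently removed the damping. Breit [B] obtained strong solutions in general geometry up to self-contact or degeneracy, and asked for a distance estimate beyond the setting of [GH]. Weak solutions allowing contact were constructed in [CGH].

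In three dimensions, weak solutions exist until the first contact. This is due to [CDEG] for $\nu>0$ and to [G] without damping. A three-dimensional no-contact theorem was posed as a problem in [BR, Remark 4.6]. The best results I know are by Bukal, Kukavica, Li and Muha, for $\nu=0$ on the torus:

* There are global solutions without contact if the energy is small relative to the mean height [BKLM2].
* A weak solution has no contact if it is *assumed* to satisfy $u\in H^1_tL^2$ and $h\in L^\infty_tH^{10/3}\cap H^1_tH^1$ [BKLM1].

Finite-time contact is known for rough *rigid* bodies [GVH], and for a beam with *slip* conditions [TW].

### New results

Weak solutions and their energy bound $E$ are defined in Section 2.

**Theorem 1 (no contact).** *Let $\nu>0$, $\min h_0>0$ and $h_0\in H^3_{\rm loc}(\omega)$. A weak solution exists on $[0,T]$, and every weak solution satisfies*
$$h\in L^\infty(0,T;H^3_{\rm loc}(\omega)),\qquad \min_{[0,T]\times\overline\omega}h\ge c>0 .$$
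*The constant $c$ depends only on $\omega,\nu,\gamma,h_0$ and upper bounds for $T$ and $E$.*

In particular, for such $h_0$ the solutions of [CDEG] exist for all time.

**Theorem 2 (contact).** *In each of the following cases there is a weak solution with $\min h_0>0$ that touches the bottom in finite time.*

*(a) $\omega$ is the unit disc, $\nu$ is sufficiently large, and $u_0,h_1,f,g$ all vanish. Here $h_0\in C^{1,1/5}$ is a fixed function, smooth except at the centre.*

*(b) $\omega$, $\nu>0$ and $\sigma<3$ are arbitrary, for suitable data with $h_0\in H^\sigma(\omega)$ and $f,g\in L^\infty_tL^2$.*

*(c) $\nu=0$, for suitable smooth initial data, $f\in L^\infty_tL^2$ and $g\in L^2_tL^s\subset L^2_tH^{-1}$ with some $s>1$. The solution is smooth before contact.*

By (b) and (c), one cannot lower the exponent 3 in Theorem 1 or drop the assumption $\nu>0$. For $\nu=0$, contact is nevertheless exceptional.

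**Theorem 3 (square-root damping).** *Let $\nu=0$, $\gamma>0$ and $1/h_0\in L^1(\omega)$; initial contact is allowed. There is a weak solution on $[0,T]$ with $h\in L^2(0,T;H^3_{\rm loc})$ and*
$$\sup_{t}\int_\omega\frac{dx}{h(t,x)}<\infty,\qquad \int_0^T\log\frac1{\min_xh(t,x)}\,dt<\infty .$$
*In particular, the contact times form a closed set of measure zero. If $\min h_0>0$, every weak solution satisfies these bounds up to its first contact time $T_*$. If such a time exists, then for some $\omega'\Subset\omega$ and all $t<T_*$,*
$$\|h(t)\|_{H^3(\omega')}^2\ge c\log\frac1{T_*-t}-C .$$

I do not decide whether contact can occur when $\nu=0$ and $f=g=0$, and I do not treat curved reference geometries.

We use the lubrication test field of [GH], written in three dimensions in [BKLM1]. The estimates of [BKLM1] lead to $\int|\nabla^2h|^2/h$, which is controlled there by assuming bounded curvature. We instead bound all errors through $|\nabla h|/\sqrt h$ in $L^4$ and $L^8$. They are then exactly quadratic in the dissipation and $\|h\|_{H^3}$, so the estimate closes for every weak solution. Although $H^3\not\subset C^{1,1}$ in the plane, the loss is only the square root of a logarithm, which is small enough to exclude contact.

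## 2. Weak solutions

For $\varphi\in C_c^\infty(\omega\times(0,\infty);\mathbb R^2)$ define the pair $\mathsf T\varphi=(\phi,b)$ by
$$\phi=\Big(\varphi,-\int_0^z\operatorname{div}\varphi\Big),\qquad b=-\int_0^\infty\operatorname{div}\varphi\,dz .$$
Then $D\cdot\phi=0$. If $\operatorname{supp}\varphi\subset\Omega_h$, then $\phi=be_3$ near and above the graph of $h$.

A *weak solution* is a pair $(u,h)$ with the following properties.

1. We have $h\ge0$, $h(0)=h_0$, $h-1\in L^\infty_tH_0^2$, $h_t\in L^\infty_tL^2\cap L^2_tH^1_0$ and $\nu h_t\in L^2_tH^2_0$.
2. The norm $\|u\|_{L^2(\Omega_h)}$ is bounded in time. Extended by $h_te_3$ above the graph, $u$ lies in $L^2_tH^1(Z)$, where $Z=\omega\times(0,M)$ and $M>\sup h$. It is solenoidal and vanishes on the bottom and the sides of $Z$.
3. Let $Q=\{(t,x,z):0\le t<T,\ (x,z)\in\Omega_{h(t)}\}$. For all $\varphi\in C_c^\infty(Q)$ and $(\phi,b)=\mathsf T\varphi$,
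$$
\begin{aligned}
&\int_0^T\!\!\int_{\Omega_h}\big(-u\cdot\phi_t-u\otimes u:D\phi+Du:D\phi-f\cdot\phi\big)-\int_0^T\langle g,b\rangle\\
&+\int_0^T\!\!\int_\omega\big(-h_tb_t+\Delta(h+\nu h_t)\Delta b+\gamma\nabla h_t\cdot\nabla b\big)
=\int_{\Omega_{h_0}}u_0\cdot\phi(0)+\int_\omega h_1b(0).
\end{aligned}\tag{2}
$$

These test pairs are of the type used in [CGH]. They are among those used in [CDEG], so the definition includes the solutions constructed there.

Put $d(t)=\|Du\|_{L^2(\Omega_h)}+\|\nabla h_t\|_2+\|f\|_2+\|g\|_{H^{-1}}$. Let $E$ be an upper bound for
$$\|u_0\|_2^2+\|h_1\|_2^2+\operatorname*{ess\,sup}_t\big(\|u\|_{L^2(\Omega_h)}^2+\|h_t\|_2^2+\|\Delta h\|_2^2\big)+\int_0^T\big(d^2+\nu\|\Delta h_t\|_2^2\big)dt .$$
For solutions satisfying the energy inequality, $E$ is controlled by the data. In Sections 2 and 3, $C$ depends only on $\omega,\gamma,E$.

The Sobolev and Agmon inequalities give
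$$\|h(t)\|_{C^{1/2}}\le C,\qquad \|h(t)-h(s)\|_\infty\le C|t-s|^{1/2}.\tag{3}$$
The flux $q=\int_0^hu'\,dz$ lies in $H_0^1(\omega)$ for a.e. $t$, and $h_t+\operatorname{div}q=0$.

Let $U(x)$ and $V(x)$ be the $L^2(0,h(x))$ norms of $u(x,\cdot)$ and $Du(x,\cdot)$. Then
$$U\le hV,\qquad \|V\|_2\le d,\qquad \|U\|_4^2+\|h_t\|_4^2+\|h_t\|_4\le Cd.\tag{4}$$
The first bound is Poincaré's inequality in $z$. The last follows from Ladyzhenskaya's inequality in $H_0^1(\omega)$, applied to $h_t$ and to $x\mapsto\|u(x,\cdot)\|_{L^2(0,M)}$.

If $F\in W^{1,p}(Z;\mathbb R^3)$, $p>1$, vanishes on the bottom and sides, then
$$\int_{\Omega_h}D\cdot F=\int_\omega F(x,h(x))\cdot(-\nabla h,1)\,dx.\tag{5}$$
For smooth $F$ this is the chain rule. It extends by density, because $F\mapsto F(\cdot,h)$ is continuous into $L^p(\omega)$ and $\nabla h\in L^{p'}$.

Finally, let $H>0$ on $\mathbb R^2$, with $H-1\in W^{2,p}$ compactly supported and $p\ge2$. Then (see [LV])
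$$\big\||\nabla H|^2/H\big\|_p\le C_p\|\nabla^2H\|_p.\tag{6}$$
Indeed, integration by parts gives
$$\int|\partial_iH|^{2p}H^{-p}=\frac{2p-1}{p-1}\int H^{1-p}|\partial_iH|^{2p-2}\partial_i^2H,$$
and Hölder's inequality yields (6).

## 3. The lubrication identity

Assume that $h>0$ on $[0,T_1]\times\overline\omega$. Let $\chi(s)=3s^2-2s^3$ on $[0,1]$ and $\chi(s)=1$ for $s\ge1$. For a field $\Psi(t,x)\in\mathbb R^2$ set
$$A=\Psi\,\chi(z/h),\quad \phi=(\partial_zA,-\operatorname{div}A),\quad b=-\operatorname{div}\Psi,\quad \beta=\frac{|\nabla h|}{\sqrt h},\quad\psi=\frac{|\Psi|}{\sqrt h}.$$
By (6), $\|\beta\|_4\le C$. Let $P(t)=\int_{\Omega_h}u\cdot\phi+\int_\omega h_tb$, where $P(0)$ is formed with $u_0,h_1$.

**Lemma 4.** *Let $\Psi\in H^1(0,T_1;H^3)$ be supported in a fixed compact subset of $\omega$. For a.e. $t<T_1$,*
$$P(t)-P(0)+\int_0^t\!\!\int_\omega\Big(\Delta(h+\nu h_t)\Delta b+12\,\frac{q\cdot\Psi}{h^3}\Big)=\int_0^t\mathcal R(\Psi),\tag{7}$$
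*where $\mathcal R$ is linear in $\Psi$. With $I=\|\nabla\Psi\|_2+\|\psi\|_4$, we have $|P|\le CI$ and*
$$
\begin{aligned}
|\mathcal R(\Psi)|\le{}&Cd\,\Big(I+\|\Psi\|_{H^2}+\|\Psi_t\|_2+\|\psi h_t\|_2+\|\psi\nabla^2h\|_2+\|\psi\beta^2\|_2\Big)\\
&+Cd^{3/2}\big(\|\nabla\Psi\|_4+\|\psi\beta\|_4\big)+Cd^{7/4}\|\psi\|_8 .
\end{aligned}\tag{8}
$$
*The constants do not depend on $\min h$, $\nu$ or $T_1$.*

**Proof.** *Admissibility.* First let $\Psi\in C_c^\infty([0,T_1)\times\omega)$. Choose smooth $\chi_n\to\chi$ such that $\chi_n=0$ near $0$, $\chi_n=1$ near $[1,\infty)$, and $\chi_n''\to\chi''$ boundedly a.e. Let $h^\epsilon$ be a space-time mollification of $h$. Then $h^\epsilon\to h$ uniformly, in $L^4_tH^2$, and in $H^1_tH^1$.

For fixed $n$ and small $\epsilon$, the function $\varphi=\partial_z[\Psi\chi_n(z/h^\epsilon)]$ belongs to $C_c^\infty(Q)$. Let $\epsilon\to0$ and then $n\to\infty$. The corresponding fields converge to $\phi$ in $L^4_tH^1\cap H^1_tL^2$, and $b$ does not change. Since $u\otimes u\in L^{4/3}_tL^2$, identity (2) holds for $(\phi,b)$.

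*The identity.* We have $\chi'''=-12$ on $(0,1)$, and $u'$ vanishes at both ends of each vertical column. Hence
$$\int_{\Omega_h}\partial_zu'\cdot\partial_z\phi'=12\int_\omega \frac{q\cdot\Psi}{h^3}.$$
Also $\partial_zu_3\,\partial_z\phi_3=\operatorname{div}u'\operatorname{div}\phi'$. In this term and in $\nabla u':\nabla\phi'$, move the derivative from $u'$ to $\phi'$. There is no boundary term: $u'\in H^1_0(Z)$ vanishes outside $\Omega_h$, and $\phi'|_{\Omega_h}$ is a polynomial in $z$ with $H^2$ coefficients.

Apply (5) to $(u_3A_t,0)$ and to $u(u\cdot\phi)$. We obtain the distributional form of (7), with
$$
\begin{aligned}
\mathcal R={}&\int_{\Omega_h}\big(u'\cdot\partial_zA_t+\nabla u_3\cdot A_t\big)
+\int_{\Omega_h}\big(u'\cdot(\Delta+\nabla\operatorname{div})\partial_zA+\nabla u_3\cdot\nabla\operatorname{div}A\big)\\
&-\int_{\Omega_h}(u\cdot D)u\cdot\phi+\int_{\Omega_h}f\cdot\phi+\langle g,b\rangle\\
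&+\int_\omega\big((h_t\nabla h+\nabla h_t)\cdot\Psi_t+h_t^2b-\gamma\nabla h_t\cdot\nabla b\big).
\end{aligned}
$$

*The bounds.* In $\Omega_h$, differentiation gives
$$
\begin{gathered}
|\phi'|\le C\psi h^{-1/2},\qquad |\phi_3|\le C(|\nabla\Psi|+\psi\beta),\\
\sqrt h\,\big(|A_t|+h|\partial_zA_t|\big)\le C(|\Psi_t|+\psi|h_t|),\\
\sqrt h\,\big(|\nabla^2A|+h|\nabla^2\partial_zA|\big)\le C\big(|\nabla^2\Psi|+\beta|\nabla\Psi|+\psi|\nabla^2h|+\psi\beta^2\big).
\end{gathered}
$$
The first line gives $\|\phi\|_{L^2(\Omega_h)}\le CI$. This bounds $P$ and the term containing $f$.

By (4), $\int_0^h(|Du|+|u|/h)\,dz\le2\sqrt h\,V$. Moreover $\|\beta\nabla\Psi\|_2\le C\|\Psi\|_{H^2}$. The second and third lines therefore bound the first two integrals in $\mathcal R$ as claimed in (8).

For the convective term, $Uh^{-1/2}\le U^{1/2}V^{1/2}$ gives
$$\int_{\Omega_h}|u||Du||\phi|\le C\|V\|_2^{3/2}\|U\|_4^{1/2}\|\psi\|_8+C\|V\|_2\|U\|_4\big(\|\nabla\Psi\|_4+\|\psi\beta\|_4\big).$$
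By (4), this is bounded by the second line of (8). The remaining terms are at most $Cd(\|\Psi_t\|_2+\|\Psi\|_{H^2})$.

*Density.* With $C_*$ depending also on $\min h$, these bounds and the Sobolev and Ladyzhenskaya inequalities give
$$|P|\le C_*\|\Psi\|_{H^1},\qquad|\mathcal R(\Psi)|\le C_*\big(d\|\Psi\|_{H^2}+d\|\Psi_t\|_2+d^2\|\Psi\|_{H^1}\big).\tag{9}$$
So $P$ and $\mathcal R$ are continuous, into $L^\infty_t$ and $L^1_t$ respectively, on
$$\mathcal X=L^2_tH^2_0\cap H^1_tL^2\subset C_tH^1 .$$
Their formulas and the bound (8) remain valid on $\mathcal X$. The elastic term is continuous on $L^2_tH^3$, so density and a cutoff in time give (7). ∎

## 4. The distance estimate

In this section $C$ may also depend on upper bounds for $T$ and $\nu$. By (3), there is a compact $K\subset\omega$, depending only on $\omega$ and $E$, such that $h\ge1/2$ outside $K$. Any larger compact set works as well. Fix $\zeta\in C_c^\infty(\omega;[0,1])$ with $\zeta=1$ near $K$, and put
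$$\xi=\zeta(h-1),\qquad N(t)=1+\|\xi(t)\|_{H^3},\qquad S(t)=\int_\omega\frac{dx}{h}.$$

**Proposition 5.** *If $h>0$ on $[0,T_1]\times\overline\omega$, then*
$$\operatorname*{ess\,sup}_{t<T_1}\big(S+\nu N^2\big)+\int_0^{T_1}N^2\,dt\le C\big(1+S(0)+\nu N(0)^2\big).\tag{10}$$
*The terms containing $\nu$ are omitted when $\nu=0$.*

**Proof.** We may assume that the right side is finite.

*Step 1: qualitative regularity.* Let $J_\epsilon$ be an even mollifier in $x$, and let $\xi_\epsilon=J_\epsilon\xi$. Use (7) with $\Psi_\epsilon=\nabla(\zeta J_\epsilon\xi_\epsilon)$. Set $y=h-1+\nu h_t$, extended by zero. The elastic term equals
$$-\langle\zeta\Delta^3y,J_\epsilon\xi_\epsilon\rangle=\|\nabla\Delta\xi_\epsilon\|_2^2+\frac\nu2\frac d{dt}\|\nabla\Delta\xi_\epsilon\|_2^2+\langle[\Delta^3,\zeta]y,J_\epsilon\xi_\epsilon\rangle .$$
The commutator has order five, so it maps $H^2$ to $H^{-3}$. Thus
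$$
\begin{aligned}
&\frac\nu2\|\nabla\Delta\xi_\epsilon(t)\|_2^2+\int_0^t\Big(\|\nabla\Delta\xi_\epsilon\|_2^2+12\int_\omega\frac{q\cdot\Psi_\epsilon}{h^3}\Big)\\
&\qquad\le C\nu N(0)^2+|P(t)|+|P(0)|+\int_0^t\big(\mathcal R(\Psi_\epsilon)+C\|y\|_{H^2}\|\xi_\epsilon\|_{H^3}\big).
\end{aligned}\tag{11}
$$
We have $\|y\|_{L^2_tH^2}\le C$ and
$$\|\Psi_\epsilon\|_{H^1}\le C,\qquad\|\partial_t\Psi_\epsilon\|_2\le Cd,\qquad\|\Psi_\epsilon\|_{H^2}\le C\|\xi_\epsilon\|_{H^3}\le C(1+\|\nabla\Delta\xi_\epsilon\|_2).$$
The flux term is bounded by $C_*$. Hence (9) and Young's inequality bound $\xi_\epsilon$ in $L^2_tH^3$, uniformly in $\epsilon$.

It follows that $\xi\in L^2_tH^3$ and that $\Psi_\epsilon\to\Psi:=\nabla(\zeta\xi)$ in $\mathcal X$. So (11) holds with $\xi,\Psi$ in place of $\xi_\epsilon,\Psi_\epsilon$.

*Step 2: removing the dependence on $\min h$.* On $K$ we have $h=1+\xi$, $\Psi=\nabla h$ and $\psi=\beta$. Outside $K$ we have $h\ge1/2$. Ladyzhenskaya's inequality gives
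$$\|\nabla^2\xi\|_4+\|\nabla\Psi\|_4\le CN^{1/2}.$$
On $K$, use (6) with $H=1+\xi$ and $p=2,4$. Outside $K$, use Sobolev's inequality. This yields
$$\|\beta\|_4+\|\psi\|_4\le C,\qquad\|\beta\|_8+\|\psi\|_8\le CN^{1/4}.$$
Consequently $I\le C$, also at $t=0$. Furthermore,
$$\|\psi h_t\|_2\le Cd,\qquad \|\psi\beta^2\|_2+\|\psi\beta\|_4\le CN^{1/2},$$
$$\|\psi\nabla^2h\|_2\le\|\psi\|_4\|\nabla^2\xi\|_4+C\|\Psi\|_\infty\le CN .$$
Lemma 4 now gives $|P|\le C$ and
$$|\mathcal R(\Psi)|\le C\big(d^2+dN+d^{3/2}N^{1/2}+d^{7/4}N^{1/4}\big)\le C(d^2+dN).$$

Finally, $h_t=-\operatorname{div}q$ implies
$$12\int_\omega\frac{q\cdot\nabla h}{h^3}=6\int_\omega\frac{\operatorname{div}q}{h^2}=6\,\frac{dS}{dt}.$$
Replacing $\nabla h$ by $\Psi$ changes the left side by at most $C$, since the two fields differ only where $h\ge1/2$. Insert these facts in (11) and absorb the terms linear in $N$. This gives (10). ∎

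**Lemma 6.** *At any time when $N$ and $S$ are finite, $\delta=\min_xh$ is positive and*
$$\log(1/\delta)\le CN^2(1+S)^2 .$$

**Proof.** We may assume $\delta<1/4$. Then $\delta$ is the minimum of the $C^1$ function $1+\xi$ on $\mathbb R^2$, attained at some $x_0$. For $r=|x-x_0|\le1/2$, Fourier inversion, $\nabla\xi(x_0)=0$ and the Cauchy–Schwarz inequality give the Brezis–Wainger-type bound
$$|\xi(x)-\xi(x_0)|\le C\int\min(r^2|\kappa|^2,r|\kappa|)\,|\hat\xi(\kappa)|\,d\kappa\le CNr^2\sqrt{\log(1/r)} .$$
Thus $1+\xi\le CNr^2\sqrt{\log(1/r)}$ for $\sqrt\delta\le r\le1/2$. Since $1+\xi\ge1/2$ outside $K$,
$$S+2\ge\int_{|x-x_0|<1/2}\frac{dx}{1+\xi}\ge\frac1{CN}\int_{\sqrt\delta}^{1/2}\frac{dr}{r\sqrt{\log(1/r)}} .$$
The last integral diverges if $\delta=0$. Otherwise it equals $\sqrt{2\log(1/\delta)}-2\sqrt{\log2}$. ∎

**Proof of Theorem 1.** Existence is Proposition 7 below. On any interval $[0,T_1]$ without contact, (10) bounds $S$ and $N$ independently of $T_1$, because $\nu>0$. Lemma 6 gives $h\ge c$ there. Since $h$ is continuous and $\min h_0>0$, there is no first contact time. Enlarging $K$ gives the $H^3_{\rm loc}$ bound. ∎

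## 5. Existence and proof of Theorem 3

We need existence with both dampings, with possible contact, and with symmetry, so we include a proof.

**Proposition 7.** *For all data there is a weak solution on $[0,T]$ satisfying the energy inequality. If $\omega$ and the data are invariant under $x\mapsto-x$, it can be chosen invariant.*

**Proof.** *Approximation.* Choose $\varphi_j\in C_c^\infty(Z;\mathbb R^2)$ containing a $C^3$-dense subset of $C_c^\infty(B)$ for every rational box $B\subset Z$. Let $X_n$ be the span of $\mathsf T\varphi_1,\dots,\mathsf T\varphi_n$. For $(u,w)$ and $\Phi=(\phi,b)$ in $X_n$, put
$$m_n(\Phi)=\int_{\Omega_h}u\cdot\phi+\int_\omega wb+\frac1n\int_Zu\cdot\phi .$$
We solve $h_t=w$, $h(0)=h_0$, together with
$$
\begin{aligned}
&\frac d{dt}m_n(\Phi)-\frac12\int_\omega w\,(u\cdot\phi)(x,h^+)+\frac12\int_{\Omega_h}\big[(u\cdot D)u\cdot\phi-(u\cdot D)\phi\cdot u\big]\\
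&+\int_{\Omega_h}Du:D\phi+n\int_{Z\setminus\Omega_h}D(u-we_3):D(\phi-be_3)\\
&+\int_\omega\big[\Delta(h+\nu w)\Delta b+\gamma\nabla w\cdot\nabla b\big]=\int_{\Omega_h}f\cdot\phi+\langle g,b\rangle
\end{aligned}
$$
for all $\Phi\in X_n$. Initially, $m_n(\Phi)=\int_{\Omega_{h_0}}u_0\cdot\phi+\int_\omega h_1b$. At this stage $h$ is allowed to become negative.

This is a Carathéodory ODE with positive definite mass matrix. Testing with $(u,w)$ gives the energy identity, including the two added nonnegative terms. The resulting bounds are independent of $n$ and $M$. Choose $M$ so that they force $h\le M-1$. The solutions $(u_n,w_n,h_n)$ then exist on $[0,T]$.

The pair $W_n=(1_{\Omega_{h_n}}u_n,w_n)$ is bounded in $L^\infty_tL^2$, and
$$d_n=\|u_n\|_{H^1(Z)}+\|w_n\|_{H^1}+\sqrt n\,\|D(u_n-w_ne_3)\|_{L^2(Z\setminus\Omega_{h_n})}$$
is bounded in $L^2_t$. Since $u_n=w_ne_3$ at $z=M$, the $L^2$ norms of $u_n-w_ne_3$ above and on the graph of $h_n^+$ are at most $Cd_n/\sqrt n$.

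Pass to weak limits, with $h_n\to h$ uniformly. Then $u=h_te_3$ outside $\Omega_h$. Since $u=0$ at $z=0$, we get $h_t=0$ a.e. on $\{h\le0\}$. Hence $h\ge0$.

*Compactness.* Consider a compact time interval on which $\operatorname{supp}\varphi_j\subset\Omega_{h(t)}$. For large $n$ the penalty term vanishes for $\Phi=\mathsf T\varphi_j$, so $m_n(\mathsf T\varphi_j)$ is bounded in $H^1_t$ there. After a diagonal extraction, it converges at every $t$ with $\operatorname{supp}\varphi_j\subset\Omega_{h(t)}$.

Fix $t$. By Rellich's theorem, any subsequence with $d_n(t)$ bounded has a further subsequence on which $W_n(t)$ converges in $L^2$. The limit has the form $(1_{\Omega_h}v,w)$. Here $v\in H^1(Z)$ is solenoidal, vanishes on the bottom and sides, and equals $we_3$ outside $\Omega_{h(t)}$.

Every such pair is an $L^2$ limit of pairs $\mathsf T\varphi$ with $\varphi\in C_c^\infty(\Omega_{h(t)})$. To see this, take $1_{z>\epsilon}\,v'(x,z+\epsilon)$, cut it off near $\partial\omega$, and mollify. These functions converge to $v'$ in $L^2_zH^1_0(\omega)$, and $v_3=-\int_0^z\operatorname{div}v'$.

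The limit is therefore determined by the numbers $\lim_n m_n(\mathsf T\varphi_j)(t)$, and does not depend on the subsequence. Consequently, for every $\epsilon>0$,
$$\big(\|W_n(t)-W_l(t)\|_2-\epsilon d_n(t)-\epsilon d_l(t)\big)^+\to0\qquad(n,l\to\infty).$$
By dominated convergence, $(W_n)$ is Cauchy in $L^1_tL^2$, and hence in $L^2_tL^2$.

*The limit.* We can now pass to the limit for test functions $\alpha(t)\varphi_j$ compactly supported in $Q$. By (5), the limiting boundary and convective terms add up to $-\int_{\Omega_h}u\otimes u:D\phi$. Sums of these test functions approximate every $\varphi\in C_c^\infty(Q)$ in $C^3$, so (2) holds. Lower semicontinuity gives the energy inequality.

In the symmetric case, enlarge $X_n$ by its reflection and solve the ODE in the invariant subspace. The equations for anti-invariant test pairs then hold automatically. ∎

**Proof of Theorem 3.** Choose $h_0^n\in1+C_c^\infty(\omega)$ within distance $1/(2n)$ of $(1-\frac1n)h_0+\frac1n$, in both $H^2$ and $L^\infty$. Then $h_0^n>0$, and $h_0^n\ge h_0/2$ for $n\ge2$. Choose $\nu_n\downarrow0$ with $\nu_n\|h_0^n\|_{H^3}^2\le1$.

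Proposition 7 gives solutions with damping $(\nu_n,\gamma)$. They have a common bound $E$, since $\gamma>0$. By Theorem 1 they have no contact, so (10) holds on $[0,T]$ uniformly in $n$.

The compactness argument above applies, now without the two added terms, and $\nu_n\Delta\partial_th_n\to0$ in $L^2_tL^2$. The limit is a weak solution with $\nu=0$. Fatou's lemma and lower semicontinuity give $\sup S+\int_0^TN^2<\infty$. Lemma 6 gives the logarithmic bound.

For an arbitrary weak solution with $\min h_0>0$, apply Proposition 5 on $[0,T_1]$ for every $T_1<T_*$. The rate follows from Lemma 6 and $\min h(t)\le C(T_*-t)^{1/2}$, which is a consequence of (3). ∎

## 6. Contact without forces: Theorem 2(a)

We choose the volume of fluid so small that the elastic equilibrium would cross the bottom. A rough tip then meets too little resistance to be stopped.

Let $k=6/5$, $r=|x|$ and $h_\infty=1-2(1-r^2)^2$. This function is clamped, increasing in $r$, and has mean $1/3$. Also $\Delta^2h_\infty$ is constant and $h_\infty(0)=-1$.

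Fix a positive, radial, nondecreasing $h_0$ with mean $1/3$. Require it to be smooth for $r>0$, equal to $h_0(0)+r^k$ near $0$, and equal to $1$ near $r=1$. For $0\le t\le\nu$ set
$$\bar h=e^{-t/\nu}h_0+(1-e^{-t/\nu})h_\infty .$$
With some $c>0$ independent of $\nu$,
$$\bar h+\nu\bar h_t=h_\infty,\qquad\bar h(t,x)\ge\bar h(t,0)+2cr^k,\qquad\bar h(\nu,0)\le\tfrac2e-1<-\tfrac14 .\tag{12}$$

Let $(u,h)$ be a symmetric solution on $[0,\nu]$ given by Proposition 7. Its bound $E$ is independent of $\nu\ge1$, as are all constants below. The function $v=h-\bar h$ is even in $x$, lies in $H_0^2$, has mean zero, and vanishes at $t=0$.

Suppose that $h>0$ on $[0,\nu]$. Let $T_1\in(0,\nu]$ be maximal such that $h\ge cr^k$ on $[0,T_1]$.

Let $\Psi\in C_c^\infty(\omega)$ be odd and independent of time. Then $|\Psi|\le Cr^{9/10}\|\Psi\|_{H^2}$. On $[0,T_1]$ it follows that
$$\|\psi\|_\infty+\|h^{-3/2}\Psi\|_2\le C\|\Psi\|_{H^2}.$$
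By (4), $|q|\le h^{3/2}V$. Together with Lemma 4 and $\|\beta\|_4\le C$, this gives
$$|P|\le C\|\Psi\|_{H^2},\qquad\Big|\int_\omega\frac{q\cdot\Psi}{h^3}\Big|+|\mathcal R(\Psi)|\le C(d+d^2)\|\Psi\|_{H^2}.$$

Put $Y=\nu v+\int_0^tv$. We have $\int_0^\nu(d+d^2)\le C\sqrt\nu$ and $\int\Delta h_\infty\,\Delta\operatorname{div}\Psi=0$. So (7) and continuity in time give
$$\Big|\int_\omega\Delta Y(t)\,\Delta\operatorname{div}\Psi\Big|\le C\sqrt\nu\,\|\Psi\|_{H^2}\qquad(t\le T_1).$$
For even $\Psi$ the left side vanishes, so the bound holds for all $\Psi\in C_c^\infty(\omega)$.

By Bogovskiĭ's theorem, every $b\in C_c^\infty(\omega)$ of mean zero equals $\operatorname{div}\Psi$ for some $\Psi\in C_c^\infty(\omega)$ with $\|\Psi\|_{H^2}\le C\|b\|_{H^1}$. Hence
$$\Big|\int_\omega\Delta Y\Delta b\Big|\le C\sqrt\nu\,\|b\|_{H^1}$$
for all $b\in H_0^2$ of mean zero. Taking $b=Y$ gives $\|Y\|_{H^2}\le C\sqrt\nu$. Subtracting a multiple of a fixed bump function then removes the restriction on the mean.

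Thus $\|\Delta^2Y\|_{H^{-1}}\le C\sqrt\nu$. Elliptic regularity for the clamped bilaplacian on the disc gives $\|Y\|_{H^3}\le C\sqrt\nu$. Since
$$\nu v(t)=Y(t)-\frac1\nu\int_0^te^{-(t-s)/\nu}Y(s)\,ds,$$
we obtain $\|v(t)\|_{H^3}\le C\nu^{-1/2}$ on $[0,T_1]$.

As $v$ is even and $H^3\subset C^{1,1/5}$, we have $|v(t,x)-v(t,0)|\le C\nu^{-1/2}r^k$. For large $\nu$, (12) therefore gives
$$h(t,x)\ge h(t,0)+cr^k>cr^k\quad\text{on }[0,T_1].$$
By continuity, $T_1=\nu$. But then $h(\nu,0)\le-\frac14+C\nu^{-1/2}<0$, a contradiction. So contact occurs by time $\nu$. ∎

## 7. Sharpness: Theorem 2(b) and (c)

After a translation, assume $\overline B_R\subset\omega$ with $R\le1$. Let $3/2\le k<2$ and $\varepsilon=1/8$. We use the backward time $\tau=T-t$.

Consider a radial function $h(\tau,x)$ on $[0,\tau_0]\times\overline B_R$ with $h(0,x)=r^k$. Suppose that, for some function $\delta(\tau)$ which is positive for $\tau>0$,
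$$
\begin{gathered}
h\asymp\delta(\tau)+r^k,\qquad|h_\tau|\le Ch^{1-\varepsilon},\qquad|h_{\tau\tau}|\le Ch^{1-2\varepsilon},\\
|\nabla^jh|+h^\varepsilon|\nabla^jh_\tau|\le Cr^{k-j}\qquad(1\le j\le4).
\end{gathered}\tag{13}
$$
Write $\mathcal Qa(r)=r^{-1}\int_0^ra(s)s\,ds$. Define the flux, the lubrication pressure and the residual by
$$q=\frac xr\,\mathcal Qh_\tau,\qquad p=12\int_r^Rh^{-3}\mathcal Qh_\tau\,ds,\qquad\mathcal E=\Delta^2(h-\nu h_\tau)-p .$$

**Lemma 8.** *Assume (13) and $\mathcal E\in L^2_\tau L^s$ for some $s>1$. For small $T$ there is a weak solution whose height equals $h$ on $B_{R/2}$ and is positive and $W^{4,\infty}$ elsewhere. Its forces satisfy $f\in L^\infty_tL^2$ and $g-1_{B_{R/2}}\mathcal E\in L^\infty_tL^2$.*

**Proof.** Take $\vartheta\in C_c^\infty(B_R)$ with $\vartheta=1$ on $B_{R/2}$. Extend $r^k$ from $B_R$ to a function $h_*$ which is smooth and positive away from $0$ and equals $1$ near $\partial\omega$. Replace $q,p,h$ by
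$$\vartheta q,\qquad\vartheta p,\qquad h_*+\int_0^\tau\operatorname{div}(\vartheta q).$$
Nothing changes on $B_{R/2}$, and $h$ stays positive elsewhere if $T$ is small. Set
$$A=q\,\chi(z/h),\qquad u=(\partial_zA,-\operatorname{div}A),\qquad\pi=p+\partial_zu_3 .$$
Then $u$ is solenoidal and satisfies the boundary conditions. Define $f$ and $g$ by (1). They are bounded outside $B_{R/2}$.

Over $B_{R/2}$ we have $\nabla p=-12q/h^3=\partial_z^2u'$. Therefore
$$f=u_t+(u\cdot D)u-\Delta u+(\nabla\partial_zu_3,0),$$
$$g=\mathcal E+h_{tt}-\gamma\Delta h_t-\nabla u_3|_{z=h}\cdot\nabla h .$$
There we can write $q=x\int_0^1h_\tau(\lambda x)\lambda\,d\lambda$, and $c\lambda^kh(x)\le h(\lambda x)\le Ch(x)$. So (13) gives $|q_t|\le Crh^{1-2\varepsilon}$ and
$$|\nabla^jq|\le Ch^{1-\varepsilon}r^{1-j}\quad(j=0,1),\qquad|\nabla^jq|\le Ch^{-\varepsilon}r^{k+1-j}\quad(j=2,3,4).$$
Since $|\nabla^jh|/h\le Cr^{-j}(r^k/h)$ and $r^k\le Ch$, the quantities $h^i|\nabla^j\partial_z^iA|$ obey the same bounds in $\Omega_h$. It follows that
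$$|u'|\le Crh^{-\varepsilon},\qquad |u_3|\le Ch^{1-\varepsilon},\qquad|Du|\le Crh^{-1-\varepsilon},$$
$$|u_t|+|(u\cdot D)u|\le C(r+h)h^{-2\varepsilon}\le C,$$
$$|\Delta u|+|\nabla\partial_zu_3|\le Ch^{-\varepsilon}\big(r^{k-1}/h+r^{k-2}\big).$$
Integrating over columns of height $h\ge cr^k$ gives
$$\|Du\|_{L^2(\Omega_h)}^2+\|f\|_{L^2(\Omega_h)}^2\le C+C\int_0^R\big(r^{3-k-2k\varepsilon}+r^{k-1-2k\varepsilon}+r^{2k-3}\big)dr<\infty,$$
uniformly in time.

By (13), $h$ and $h_t$ are bounded in $H^2$, while $h_{tt}$ and $\nabla u_3\cdot\nabla h$ are bounded. This proves the claim about $g$. On compact subintervals of $[0,T)$ the graph is $C^1$ and $(u,\pi)$ is bounded in $H^2\times H^1$. Integration by parts gives (2). ∎

**Proof of Theorem 2(b).** Choose $k\in[3/2,2)$ with $k+1>\sigma$. Choose an integer $m\ge8$ with $\mu:=4-2k-3k/m>0$. We seek
$$h=\tau^m+e^{\tau/\nu}r^k+\theta(\tau,r),\qquad\theta(0,\cdot)=0,$$
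with $\mathcal E=0$. The rough term $e^{\tau/\nu}r^k$ cancels in $h-\nu h_\tau$.

Let $X$ and $X_1$ be the Banach spaces of continuous functions on $(0,R]$ with norms $\sup r^{-2}|\theta|$ and $\sup r^{3-\mu}|G|$. Let $\mathcal Ja=\int_0^r\mathcal Qa$ be the radial inverse Laplacian, and set
$$\mathcal LG=\mathcal J^2\Big(12\int_r^RG\Big).$$
Direct integration gives, with $C$ independent of $R$,
$$|\nabla^j\mathcal LG|\le Cr^{2+\mu-j}\|G\|_{X_1}\qquad(0\le j\le4).\tag{14}$$
Hence $\|\mathcal L\|_{X_1\to X}\le CR^\mu$. Also $\mathcal LG\in H^3\cap W^{4,1}(B_R)$, and $\Delta^2\mathcal LG=12\int_r^RG$ in distributions. It therefore suffices to solve
$$\theta-\nu\theta_\tau=\mathcal L(G_0+G_1\theta_\tau),\tag{15}$$
where
$$G_0=h^{-3}\mathcal Q\big(m\tau^{m-1}+\nu^{-1}e^{\tau/\nu}r^k\big),\qquad G_1a=h^{-3}\mathcal Qa .$$

For $0\le\tau\le1$ and $\|\theta\|_X\le1/2$ we have $h\asymp\tau^m+r^k$. If $\|a\|_X\le1$, then $|G_0|+|G_1a|\le Crh^{-2-1/m}$. Each of the first two derivatives with respect to $(\tau,\theta)$ costs at most a factor $Ch^{-1/m}$. All these quantities are thus bounded by
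$$Crh^{-2-3/m}\le Cr^{\mu-3}.$$
So $G_0$ and $G_1$ are $C^1$ functions of $(\tau,\theta)$, with values in $X_1$ and in the bounded operators $X\to X_1$ respectively. Their bounds are independent of $R$.

For small $R$, the operator $\nu+\mathcal LG_1$ is invertible on $X$. Then (15) is the ODE
$$\theta_\tau=(\nu+\mathcal LG_1)^{-1}(\theta-\mathcal LG_0),$$
which has a local solution $\theta\in C^2([0,\tau_0];X)$. With $G=G_0+G_1\theta_\tau$,
$$\theta=-\frac1\nu\int_0^\tau e^{(\tau-s)/\nu}\mathcal LG\,ds .$$
By (14) and (15), $|\nabla^j\theta|+|\nabla^j\theta_\tau|\le Cr^{2+\mu-j}$ for $j\le4$. Thus (13) holds and $\theta(\tau)\in H^3$.

Lemma 8 gives a solution with $f,g\in L^\infty_tL^2$ which touches the bottom at $t=T$, $x=0$. Since $r^k\in H^\sigma_{\rm loc}(\mathbb R^2)$ for $\sigma<k+1$, its initial height lies in $H^\sigma$. ∎

**Proof of Theorem 2(c).** Take
$$k=2-\tfrac3{64},\qquad\ell=\tau^8,\qquad\rho=(\ell^2+r^2)^{1/2},\qquad h=\rho^k .$$
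Differentiation gives (13). Moreover,
$$\mathcal Qh_\tau=\frac{8\ell^2}{\tau}\,\frac{\rho^k-\ell^k}{r}\le C\tau^{-1}\ell^2\rho^{k-1}.$$
Hence $|p|\le C\tau^{-1}\ell^2\rho^{-2k}$. Also $|\Delta^2h|\le C\rho^{k-4}$. With $s'$ the exponent conjugate to $s$,
$$\|p\|_{L^s}\le C\tau^{-1/4-16/s'},\qquad\|\Delta^2h\|_{L^s}\le C\tau^{-3/8-16/s'} .$$
Both are square integrable in $\tau$ when $s'>128$, so Lemma 8 applies. All functions in the construction are smooth for $\tau>0$. ∎
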